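\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pp}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}

\title[Godeaux surfaces are logarithmic transforms]{Godeaux surfaces are logarithmic transforms of a del Pezzo surface}
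\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every Godeaux surface with torsion $\Z_m$, $2\le m\le 5$, and the Barlow surface for $m=1$, is diffeomorphic to the logarithmic transform of multiplicity $m$ of the del Pezzo surface of degree 1 along one fixed nullhomologous torus. We also show that the Barlow surface has a handle decomposition without 1- and 3-handles.
\smallskip

\noindent{\em 2020 Mathematics Subject Classification:} 14J29, 14J80, 57K40, 57R65.

\noindent{\bf Keywords:} Godeaux surface, Barlow surface, semi-smooth surface, fibre sum, torus surgery, handle decomposition.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

By a {\em Godeaux surface} we mean a smooth minimal complex surface of general type with $p_g=q=0$ and $K^2=1$. Its torsion group is $\Z_m$ with $m\le 5$ (\cite{Mi}, \cite{Reid}), and its Betti numbers are those of the del Pezzo surface of degree 1,
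$$P:=\CP\#8\CPb.$$
The first simply connected example, the {\em Barlow surface} \cite{Barlow}, is homeomorphic but not diffeomorphic to $P$ (\cite{Kot}).

The analogous surfaces with $K^2=0$, those of Enriques and Dolgachev, are obtained from a rational surface by logarithmic transformations, and this is the basis of the study of their topology. We show that, in the smooth category, Godeaux surfaces arise in the same way.

The first step is to cut them into two ruled surfaces. A triple cover $p$ and a double cover $g$ of a torus by a surface $\Sigma$ of genus 2 determine blown up elliptic ruled surfaces $M_p$ and $M_g$, both fibred over $\pp^1$ with fibre $\Sigma$; see \S\ref{ssec: summands}.

\begin{thm}\label{thm: sum}
There are covers $p,g$ and a Dehn twist $\tau$ of $\Sigma$ such that the fibre sum $G_m$ of $M_p$ and $M_g$ glued by $\tau^{m-1}$ has the following properties:
\begin{itemize}
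\item[{\rm(A)}] $\pi_1(G_m)=\Z/m\Z$ for every $m\in\Z$;
\item[{\rm(B)}] for $2\le m\le 5$, every Godeaux surface with torsion $\Z_m$ is diffeomorphic to $G_m$;
\item[{\rm(C)}] the Barlow surface is diffeomorphic to $G_1$.
\end{itemize}
\end{thm}

Theorem \ref{thm: sum} is proven in Sections \ref{sec: sums} and \ref{sec: barlow}. The decomposition comes from the degeneration to semi-smooth surfaces established by Fantechi, Franciosi and Pardini \cite{FFP}.

Let $\TT\subset P$ be a smoothly embedded torus with trivial normal bundle, $\mu$ its meridian, and $\lambda$ a push-off of an essential simple curve of $\TT$. The {\em logarithmic transform} $P(m)$ of multiplicity $m$ is obtained by removing a tubular neighbourhood $T^2\times D^2$ of $\TT$ and gluing it back so that $\partial D^2$ has class $\lambda+m\mu$. Our main result is:

\begin{thm}\label{thm: main}
There are a nullhomologous torus $\TT\subset P$ and a curve $\lambda$ such that $P(m)$ is diffeomorphic to $G_m$ for all $m$. In particular:
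\begin{enumerate}
\item the Barlow surface is diffeomorphic to $P(1)$;
\item for $2\le m\le 5$, every Godeaux surface with torsion $\Z_m$ is diffeomorphic to $P(m)$.
\end{enumerate}
\end{thm}

The same decomposition settles, for the Barlow surface, two classical questions on simply connected four-manifolds:

\begin{thm}\label{thm: handles}
Let $S$ be the Barlow surface.
\begin{enumerate}
\item $S$ has a handle decomposition with one 0-handle, nine 2-handles, one 4-handle and no other handles;
\item $S\#\CP$ is diffeomorphic to $2\CP\#8\CPb$.
\end{enumerate}
\end{thm}

\begin{rem}
In the simply connected case our results concern the deformation class of the Barlow surface, which contains the 8-dimensional family of Schreyer and Stenger \cite{SS}. Reid's conjecture predicts that there are no other torsion-free Godeaux surfaces. We neither prove nor use this conjecture.
\end{rem}

\subsection{Godeaux surfaces as four-manifolds}
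We describe the earlier work closest to ours, and the ideas that we borrow from it.
\smallskip

Fintushel and Stern \cite{FS} found nullhomologous tori in $\CP\#k\CPb$, for $2\le k\le 7$ and $k=9$, on which surgery produces exotic manifolds. They asked whether all simply connected four-manifolds come from standard ones by torus surgeries. Theorem \ref{thm: main} shows that for the Barlow surface one torus is enough, and that the same torus produces the other four known families of Godeaux surfaces.

The existence of handle decompositions without 1- and 3-handles is Problem 4.18 of \cite{Kirby}. Akbulut \cite{Akbulut} found one for the Dolgachev surface $E(1)_{2,3}$, and Yasui \cite{Yasui} constructed by rational blow-down exotic rational surfaces that have one. We know of no earlier result of this kind for a surface of general type with $p_g=0$. Theorem \ref{thm: handles} (ii) is a case of the conjecture of Mandelbaum and Moishezon that simply connected algebraic surfaces dissolve after a connected sum with $\CP$.

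The fibration on $M_p$ is due to Xiao \cite{Xiao}; a perturbation of the one on $M_g$ is Matsumoto's Lefschetz fibration \cite{Mat}. Baykur and Korkmaz \cite{BK} and Akhmedov and Monden \cite{AM} used twisted fibre sums of such fibrations to construct symplectic manifolds homeomorphic to $P$, and \cite{BK} raises the question of comparing them with complex surfaces. What is new in Theorem \ref{thm: sum} is that suitable gluings give the Godeaux surfaces; we do not compare our gluings with the particular ones of those papers. A different description of simply connected Godeaux surfaces, by genus 4 pencils with computer-generated vanishing cycles, has recently been given by Szab\'o \cite{Szabo}.

The semi-smooth stable Godeaux surfaces were classified in \cite{FPR} and smoothed in \cite{FFP}, where the fundamental group of the smoothing is left undecided for $m=1,2$. The use of normal crossing degenerations and of five-dimensional handles to identify connected sums goes back to Mandelbaum \cite{Man}, and our proof of Theorem \ref{thm: handles} (ii) follows his method. In the proof of Theorem \ref{thm: handles} (i) we cancel 1-handles against vanishing cycles separately in two halves of a fibration, as in \cite{Baykur}.

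\section{Normal sums}\label{sec: normal}

We refer to \cite{GS} for handle calculus and Lefschetz fibrations.

Let $M$, $M'$ be closed oriented four-manifolds, each containing a copy of a closed connected oriented surface $\Sigma$, with opposite self-intersections. The {\em normal sum} $M\#_\Sigma M'$ is obtained by removing open tubular neighbourhoods $\nu\Sigma$ and gluing the boundaries by an orientation reversing isomorphism of circle bundles over the identity of $\Sigma$ (\cite{Gompf}). Fibre sums are a special case. We use the following standard fact: if a proper family over a disc has smooth total space and reduced central fibre $M\cup M'$, crossing normally along $\Sigma$, then the nearby fibres are diffeomorphic to $M\#_\Sigma M'$.

\begin{lem}\label{lem: normal}
Assume that the pair $(M,\Sigma)$ is obtained by blowing up a point of $\Sigma$. Then:
\begin{enumerate}
\item $M\#_\Sigma M'$ does not depend on the isomorphism of circle bundles;
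\item the sum does not change if the point is blown up on $M'$ instead;
\item if $\pi_1(\Sigma)$ maps onto $\pi_1(M)=H_1(\Sigma)/L$ and onto $\pi_1(M')=H_1(\Sigma)/L'$, then $\pi_1(M\#_\Sigma M')=H_1(\Sigma)/(L+L')$.
\end{enumerate}
\end{lem}
\begin{proof}
Up to homotopy, two isomorphisms differ by an element of $H^1(\Sigma,\Z)$. Moving the blown up point around a loop of $\Sigma$ gives a diffeomorphism of $M$ that fixes $\Sigma$ and acts on its normal bundle by the class dual to the loop, up to sign. This proves (i). Claim (ii) is \cite[Lemma 5.1]{Gompf}. The exceptional sphere kills the meridian of $\Sigma$, so (iii) follows from van Kampen's theorem.
\end{proof}

\section{Godeaux surfaces as fibre sums}\label{sec: sums}

\subsection{The two summands}\label{ssec: summands}

Let $\Sigma$ be a connected curve of arithmetic genus 2 with at most nodes. Let $p\colon\Sigma\to E$ be a finite map of degree 3 to an elliptic curve, surjective on integral $H_1$; surjectivity is automatic if $\Sigma$ is smooth. Write $p_*\OO_\Sigma=\OO_E\oplus\cE^\vee$, so that $\deg\cE=1$.

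The bundle $\cE$ is indecomposable. Otherwise $\cE^\vee$ has a summand $\mathcal A$ of rank 1 and degree $\ge0$, and $p^*\mathcal A^{-1}$ has a non-zero section. Then $\deg\mathcal A=0$ and $p^*\mathcal A$ is trivial. By the assumption on $H_1$ the unitary character of $\mathcal A$ is trivial, and this contradicts $h^0(\OO_\Sigma)=1$.

Hence $\cE$ is determined by $\det\cE$, and $V:=\pp(\cE)$ is isomorphic to $S^2E$. By \cite{CE}, $\Sigma$ embeds canonically in $V$, as a member of $|\OO_V(3)\otimes\det\cE^{-1}|$. This system is a pencil and $\Sigma^2=3$ (\cite[\S3.2 and proof of Lemma 4.4]{FFP}). Since $\Aut(\cE)=\C^*$, every cover with the given $\det\cE$ defines one member of the pencil, to which it is isomorphic over $E$. This member varies holomorphically in families.

\begin{lem}[cf.~\cite{Xiao}]\label{lem: xiao}
Assume that $\Sigma$ is smooth. The pencil $|\Sigma|$ has three distinct base points. Blowing them up gives a Lefschetz fibration $M_p\to\pp^1$ with four irreducible and three reducible singular fibres, each with one node.
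\end{lem}
\begin{proof}
For each of the four connected \'etale triple covers of $E$, identify two points of a fibre. For each of the three connected \'etale double covers, identify a point with its image in a copy of $E$. After a translation, each of these seven nodal covers has the given $\det\cE$, so it occurs in the pencil.

Three blow-ups resolve the pencil and give a surface with Euler number 3. So the sum of $e(F)+2$ over the singular fibres $F$ is 7, and each term is positive. If two base points were infinitely near, a fibre would contain an exceptional curve. It would then be an eighth singular fibre or contribute at least 2, which is impossible.
\end{proof}

Next let $g\colon\Sigma\to Y$ be a double cover of an elliptic curve by a smooth curve of genus 2, with involution $\iota$. Let $r$ be the involution $z\mapsto -z$ of $\pp^1$. We define $M_g$ as the minimal resolution of $(\Sigma\times\pp^1)/(\iota\times r)$, and we identify $\Sigma$ with the image of $\Sigma\times\{1\}$, a fibre of $M_g\to\pp^1/r$.

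The surfaces $M_p$ and $M_g$ are ruled over $E$ and $Y$, and the rulings restrict to $p$ and $g$ on $\Sigma$. We have diffeomorphisms
\begin{equation}\label{eq: ruled}
M_p\cong (T^2\times S^2)\#3\CPb,\qquad M_g\cong (T^2\times S^2)\#4\CPb .
\end{equation}

If $p$ and $g$ are only topological covers of an oriented torus, with two simple branch points, we define $M_p$ and $M_g$ by pulling back a complex structure from the torus. Any two choices are joined by a path. So the result is well defined up to a diffeomorphism that is the identity on $\Sigma$.

\subsection{Smoothings of semi-smooth surfaces}

Assume that $p$ and $g$ are holomorphic for the same complex structure on $\Sigma$. Let $X$ be the surface obtained from $V$ by identifying the points of $\Sigma$ exchanged by $\iota$. It is a semi-smooth stable Godeaux surface, with double curve $Y$ and two pinch points (\cite{FPR}). We need the following result.

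\begin{thm}[{\cite[Theorems 1.1, 1.2 and \S4.1]{FFP}}]\label{thm: ffp}
The surface $X$ has unobstructed deformations. It lies on a unique irreducible component of the moduli of stable surfaces, whose general point is a smooth Godeaux surface $S$. The line bundle $\mathcal L:=\mathcal T^1_X|_Y$ has degree 5, and $\Ext^1(\Omega_X,\OO_X)\to H^0(\mathcal L)$ is surjective.
\end{thm}

\begin{prop}\label{prop: smoothing}
The surface $S$ is diffeomorphic to $M_p\#_\Sigma M_g$.
\end{prop}
\begin{proof}
Choose a one-parameter deformation of $X$ whose class in $H^0(\mathcal L)$ has five simple zeros, away from the pinch points. Near a point of $Y=\{u=v=t=0\}$ the family is $u^2-wv^2=tf$. Here $w$ is a local coordinate on $Y$, vanishing only if the point is a pinch point, and $f|_Y$ represents the chosen section.

Put $t=s^2$ and blow up $Y$. The exceptional divisor $Z$ is the conic bundle over $Y$ with local equation $u^2-wv^2=(f|_Y)s^2$. Its discriminant has seven simple zeros, so $Z$ is smooth with seven singular fibres, and the total space is smooth along $Z$. In the chart $u=vu'$, $s=vs'$ the total space is $u'^2-w=fs'^2$ and the central fibre is $vs'=0$. Thus the central fibre is $V\cup Z$, crossing normally along $\Sigma$, and $S\cong V\#_\Sigma Z$.

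The curve $\Sigma\subset Z$ maps to $Y$ by $g$, and has intersection number 1 with each component of a singular fibre. Contracting one component of each singular fibre leaves $\Sigma$ embedded in a $\pp^1$-bundle over $Y$. This bundle is $\pp(g_*\mathcal M)$, where $\mathcal M$ is the restriction of $\OO(1)$ to $\Sigma$. So $Z$ is obtained from $\pp(g_*\mathcal M)$ by seven successive blow-ups at points of $\Sigma$. The pairs obtained in this way with $\deg\mathcal M=k$ form a smooth family over the connected variety $\Pic^k(\Sigma)\times\Sigma^7$. The pair $(Z,\Sigma)$ occurs for every $k$: twisting by $\Pic(Y)$ changes $k$ by any even number, and contracting the other component of one fibre changes its parity.

The ruling of $M_g$ has two singular fibres. They are chains with self-intersections $(-2,-1,-2)$, and $\Sigma$ meets only the middle curve, once. Hence the blow-up of $M_g$ at three general points of $\Sigma$ also belongs to one of these families, and it is diffeomorphic to $Z$ by a map that is the identity on $\Sigma$. By Lemma \ref{lem: normal} we may move the three blow-ups to $V$.
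\end{proof}

\subsection{The manifolds $G_m$}

\begin{nota}
Let $\Lambda=\Z e_1\oplus\Z e_2$ and $T=\Lambda_\R/\Lambda$. We write $\Sigma=T\#T$ and denote by $\delta$ the separating curve, so that $H_1(\Sigma)=\Lambda\oplus\Lambda$.
\end{nota}

\begin{defn}
Let $\beta$ be an endomorphism of $\Lambda$ with $\det\beta\in\{1,2\}$. An orientation preserving branched cover $q\colon\Sigma\to T$ of degree $1+\det\beta$ has {\em type $\beta$} if:
\begin{itemize}
\item $q_*(x,y)=x+\beta y$;
\item the branch points lie in a disc $\Delta$ whose preimage consists of an annulus with core isotopic to $\delta$, mapped with degree 2, and, if $\det\beta=2$, of a disc.
\end{itemize}
\end{defn}

\begin{lem}\label{lem: type}
Two covers of the same type differ by an orientation preserving homeomorphism of $T$ and a homeomorphism of $\Sigma$ isotopic to the identity.
\end{lem}
\begin{proof}
After an isotopy of $T$, the two covers have the same disc $\Delta$ and the same branch points. Over $T\setminus\Delta$ each cover has two components. They extend to the unbranched covers of $T$ given by the lattices $\Lambda$ and $\beta\Lambda$. Using the deck transformation of the second component if necessary, we identify the covers over $T\setminus\Delta$ so that the boundaries of the annuli correspond. This identification extends over $\Delta$.

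The resulting homeomorphism of $\Sigma$ preserves $\delta$ and its two sides, up to isotopy. It acts trivially on $H_1(\Sigma)$, because $q_*$ is injective on each summand. So it is isotopic to a power of the Dehn twist along $\delta$. That twist is the lift of the half twist of $\Delta$ exchanging the two branch points, so it can be absorbed in the homeomorphism of $T$.
\end{proof}

For $m\in\Z$ define $\alpha_m$ by
$$\alpha_me_1=e_2,\qquad \alpha_me_2=-2e_1+(3-m)e_2 .$$
Its characteristic polynomial is $x^2-(3-m)x+2$. The roots are non-real exactly when $1\le m\le 5$. In this range $\alpha_m$ commutes with a unique positively oriented complex structure $J$ on $\Lambda_\R$.

\begin{lem}\label{lem: existence}
For $1\le m\le 5$ there are covers $p$ of type $\alpha_m$ and $g$ of type $1$ that are holomorphic for the same complex structure on $\Sigma$.
\end{lem}
\begin{proof}
Consider the three-dimensional Siegel space of complex structures on $\Lambda_\R\oplus\Lambda_\R$ compatible with the intersection form. Those that preserve a given symplectic plane form a smooth complex surface. Take the three planes $\ker(1,\alpha_m)$, $\ker(1,1)$ and $\Lambda_\R\oplus0$. The three corresponding surfaces meet only at $J\oplus J$. So the first two contain a curve germ $J_t$ with $J_0=J\oplus J$, which leaves the third for $t\ne0$.

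The locus of polarized products is a locally finite disjoint union of translates of the third surface. Hence, for small $t\neq0$, the theta divisor of $(T\times T,J_t)$ is a smooth curve of genus 2. It degenerates to $(T\times0)\cup(0\times T)$, and we identify it with $\Sigma$ so that $\delta$ is the vanishing cycle. The homomorphisms $(1,\alpha_m)$ and $(1,1)$ from $T\times T$ to $T$ are holomorphic for suitable complex structures on the target. Their restrictions to the limit curve are finite, and \'etale away from the node. So their restrictions to $\Sigma$ have types $\alpha_m$ and $1$.
\end{proof}

Let $\gamma$ be a simple curve of class $e_1$ in the second summand of $\Sigma$. Let $\tau$ be the Dehn twist along $\gamma$, with the sign for which it acts on that summand by $e_2\mapsto e_2-e_1$. If $p$ has type $\alpha_m$, then $p\circ\tau$ has type $\alpha_{m+1}$. We fix $p$ of type $\alpha_1$ and $g$ of type $1$, and we set
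$$G_m:=M_{p\circ\tau^{m-1}}\#_\Sigma M_g .$$
This is the fibre sum of $M_p$ and $M_g$ glued by $\tau^{m-1}$. By Lemmas \ref{lem: type} and \ref{lem: normal}, any two covers of types $\alpha_m$ and $1$ give the same manifold $G_m$.

\begin{proof}[Proof of Theorem \ref{thm: sum}, {\rm(A)} and {\rm(B)}]
By Lemma \ref{lem: normal} we have $\pi_1(G_m)=\Lambda/(1-\alpha_m)\Lambda=\Z/m\Z$. For $1\le m\le5$, Lemma \ref{lem: existence} and Proposition \ref{prop: smoothing} give a Godeaux surface $S_m$ diffeomorphic to $G_m$, hence with torsion $\Z_m$. The moduli space of Godeaux surfaces with torsion $\Z_m$ is irreducible, by \cite{Reid} for $m=3,4,5$ and by \cite[Corollary 7]{DR} for $m=2$. So all these surfaces are diffeomorphic to $S_m$.
\end{proof}

\section{The Barlow surface}\label{sec: barlow}

We recall the construction of determinantal Barlow surfaces (\cite{Barlow}, \cite{Cat}, \cite[\S2]{BBKS}). Indices are taken modulo 5, and $\zeta$ is a primitive fifth root of unity. The dihedral group of order 10 acts on $\pp^3$ by $x_j\mapsto\zeta^jx_j$ and $x_j\mapsto x_{-j}$, $1\le j\le4$. Set $x_0=0$ and consider the $5\times5$ matrices
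\begin{equation}\label{eq: matrix}
A=(a_{jk}x_{j+k}),\qquad a_{jk}=a_{kj}=a_{-j,-k}.
\end{equation}
The cokernel of $A$ defines a double cover of the quintic $\{\det A=0\}$. For $A$ in a Zariski open set, this cover is smooth and branched on 20 nodes, and $\Z_5$ acts freely. The dihedral group has a lift to the cover with only isolated fixed points. The minimal resolution of the quotient by this lift is a {\em determinantal Barlow surface}. These surfaces form a connected family that contains the Barlow surface.

The lift is unique. Indeed a reflection fixes pointwise a line of the quintic, so one of its two lifts fixes a curve.

We show that $S_1$ deforms to one of these surfaces, by smoothing a double cover of $X$.

\begin{nota}\label{nota: gauss}
From now on $\Lambda=\Z[i]$ and $\alpha:=\alpha_1=1+i$, with $e_1=1$, $e_2=\alpha$. In this section $p$, $g$ are the holomorphic covers of Lemma \ref{lem: existence} for $m=1$, and $L:=\ker p_*\subset H_1(\Sigma)$.
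\end{nota}

The involution $\iota$ exchanges the summands of $H_1(\Sigma)=\Lambda\oplus\Lambda$. So $p_*$ gives an isomorphism
\begin{equation}\label{eq: five}
H_1(\Sigma)/(L+\iota L)\cong\Lambda/(1-\alpha^2)\Lambda\cong\Z_5 .
\end{equation}
On this group $\iota$ acts as $\alpha$, which equals $-1$ because $1+\alpha=i(1-\alpha^2)$.

Let $W_0$ be the normal crossing surface obtained by gluing two copies of $V$ along $\Sigma$ via $\iota$. The involution $\sigma$ exchanging the two copies acts as $\iota$ on $\Sigma$, and $W_0/\sigma=X$. The hyperelliptic involution $\eta$ of $\Sigma$ descends to $E$, so it acts on $\cE$, on $V$ and on $W_0$. We set $\Gamma:=\langle\sigma,\eta\rangle\cong\Z_2^2$.

\begin{lem}\label{lem: W}
There is a $\Gamma$-equivariant smoothing $W_t$ of $W_0$ such that:
\begin{enumerate}
\item $K_{W_t}$ is ample, $K_{W_t}^2=2$, $\chi(\OO_{W_t})=1$ and $\pi_1(W_t)=\Z_5$;
\item $\sigma$ and $\sigma\eta$ have exactly four fixed points each;
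\item $\sigma$ acts as $-1$ on $\pi_1(W_t)$, and $\sigma\eta$ acts trivially.
\end{enumerate}
\end{lem}
\begin{proof}
Let $N$ be the normal bundle of $\Sigma$ in $V$, which has degree 3. Then $\mathcal T^1_{W_0}=N\otimes\iota^*N$ has vanishing $H^1$. We claim that $H^2(T_{W_0})=0$. There is an exact sequence
$$0\to T_{W_0}\to T_V(-\log\Sigma)^{\oplus2}\to T_\Sigma\to0 .$$
By \cite[Lemma 4.3 and its proof]{FFP}, $h^2(T_V)=0$ and $h^2(T_V(-\Sigma))=1$. Since $H^1(N)=0$, we get $H^2(T_V(-\log\Sigma))=0$, and the image of $H^1(T_V(-\log\Sigma))$ in $H^1(T_\Sigma)$ is a hyperplane $\Pi$. It is enough to show that $\Pi\ne\iota\Pi$.

Let $\omega$ span $p^*H^0(K_E)$ and let $\omega'$ span the kernel of the trace $H^0(K_\Sigma)\to H^0(K_E)$. For $\xi\in\Pi$, the class $\xi\omega\in H^1(\OO_\Sigma)$ comes from $H^1(\OO_V)=H^1(\OO_E)$, so it is orthogonal to $\omega'$. Thus $\Pi$ is the annihilator of $\omega\omega'\in S^2H^0(K_\Sigma)=H^0(2K_\Sigma)$. If $\Pi=\iota\Pi$, then $\iota^*\omega$ is proportional to $\omega$ or to $\omega'$, that is, $\iota L=L$ or $\iota L=L^\perp$. Both contradict \eqref{eq: five}, since $L+L^\perp$ has index 9. This proves the claim.

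So the deformation space of $W_0$ is smooth, and its tangent space maps onto $H^0(\mathcal T^1_{W_0})$. Taking the fixed locus of $\Gamma$, we see that every invariant section $f$ of $\mathcal T^1_{W_0}$ is induced by an equivariant one-parameter deformation.

We show that $f$ can be chosen with simple zeros, none of them fixed by $\iota$ or $\iota\eta$. These two involutions fix no Weierstrass point, because point stabilizers are cyclic. If $b\in H^0(N)$ is an eigenvector of $\eta$, then $b\otimes\iota^*b$ is $\Gamma$-invariant. The divisor of such a $b$ is $\eta$-invariant of degree 3, so there are two cases.
\begin{itemize}
\item $N\cong K_\Sigma(w)$ for a Weierstrass point $w$. Then all sections of $N$ are eigenvectors, and a general $b$ works.
\item $N\cong\OO(B)\cong\OO(B')$ for complementary triples $B,B'$ of Weierstrass points. If $\iota B=B'$, we take $f$ with divisor $B+\iota B$. Otherwise $B+\iota B$ and $B'+\iota B'$ have the form $2w_1+2w_2+w_3+w_6$ and $2w_4+2w_5+w_3+w_6$, and we take a general member of the pencil that they span.
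\end{itemize}

Along $\Sigma$ the deformation has local equation $xy=tf$, so $W_t$ is smooth for small $t\ne0$. The ampleness of $K$ and the values of $K^2$ and $\chi$ are inherited from $W_0$. The total space has six nodes, and a small resolution shows that $W_t$ is a normal sum of $V$ and a six-fold blow-up of $V$. By Lemma \ref{lem: normal}, the specialization map identifies $\pi_1(W_t)$ with $\pi_1(W_0)$, which is the group \eqref{eq: five}. Since $\iota$ and $\eta$ both act on it as $-1$, this proves (i) and (iii).

Each of $\sigma$ and $\sigma\eta$ has two fixed points on $W_0$. There the total space is smooth, and the involution acts on its tangent space by $(x,y,z)\mapsto(y,x,-z)$. So the fixed locus is a smooth curve on which $t$ vanishes to order 2. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: sum}, {\rm(C)}]
The surface $W_t/\sigma$ is a deformation of $X$ with four nodes. By Theorem \ref{thm: ffp} it lies on the same irreducible component of the moduli as $S_1$. By simultaneous resolution, its minimal resolution is deformation equivalent to $S_1$. We show that this resolution is a determinantal Barlow surface.

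Let $\widetilde W$ be the universal cover of $W_t$; it has $K^2=10$, $p_g=4$, $q=0$. By Lemma \ref{lem: W}, the lifts of $\Gamma$ form a group $D\times\langle\kappa\rangle$. Here $D$ is the preimage of $\langle\sigma\rangle$ and is dihedral of order 10, while $\kappa$ lifts $\sigma\eta$ and has 20 fixed points. The surface $Q:=\widetilde W/\kappa$ is an \'etale $\Z_5$-cover of $W_t/\sigma\eta$, which is the canonical model of a Godeaux surface. So $Q$ is canonically embedded as a quintic in $\pp^3$ (\cite{Mi}, \cite{Reid}), and it has 20 nodes.

Let $\cF$ be the anti-invariant part of the direct image of $\OO(2K_{\widetilde W})$ on $Q$. It is arithmetically Cohen--Macaulay, since $H^1(nK_{\widetilde W})=0$ for all $n$. We have $H^0(\cF(-1))=0$, and by the holomorphic Lefschetz formula $H^0(\cF)$ is the regular representation of $\Z_5$. Multiplication gives a non-degenerate symmetric form $\cF\times\cF\to\OO_Q(4)$. An arithmetically Cohen--Macaulay sheaf on a hypersurface with such a form is the cokernel of a symmetric matrix (\cite[Theorem B]{Beau}, \cite{Cat}). By the values of $h^0$ just computed, here it is a $5\times5$ matrix $A$ of linear forms. After scaling, the adjugate of $A$ is the multiplication table $(y_jy_k)$ of a basis of $H^0(\cF)$.

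Choose bases $x_1,\dots,x_4$ of $H^0(K_Q)$ and $y_0,\dots,y_4$ of $H^0(\cF)$ on which a generator of $\Z_5$ acts by $\zeta^j$ and $\zeta^{-j}$ respectively. We may assume that an involution in $D$ or in $\kappa D$ acts by $x_j\mapsto x_{-j}$, $y_j\mapsto y_{-j}$. The adjugate determines $A$ up to a fourth root of unity. Hence $A$ is $\Z_5$-invariant, that is $A=(a_{jk}x_{j+k})$, and $a_{-j,-k}=\pm a_{jk}$ with a constant sign. If the sign is negative we replace $x_3,x_4$ by $-x_3,-x_4$; this leaves the formulas for the action on $\pp^3$ unchanged. So $A$ has the form \eqref{eq: matrix}. Finally $D$ has only isolated fixed points, and $\widetilde W/D=W_t/\sigma$.
\end{proof}

\section{Proof of Theorems \ref{thm: main} and \ref{thm: handles}}

\subsection{The torus}

Let $\Sigma\times I\times S^1$ be the neck of the fibre sum $G_1$. Let $\mu_0$ be the meridian of the knot $\gamma\times\{\frac12\}\subset\Sigma\times I$, and let $\ell$ be its longitude in $\Sigma\times\{\frac12\}$. A Dehn surgery on this knot, multiplied by $S^1$, is a torus surgery on $G_1$. For a suitable orientation of $\ell$, the slope $\mu_0+k\ell$ changes the gluing by $\tau^k$, so it produces $G_{k+1}$. We now identify the limit slope.

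\begin{lem}\label{lem: zero}
The surgery with slope $\ell$ produces $\CP\#8\CPb$.
\end{lem}
\begin{proof}
Call the result $G_\infty$. Write $\Sigma$ as the union of an $\iota$-invariant annulus and two one-holed tori $T_1,T_2$ exchanged by $\iota$, with $\gamma\subset T_2$. Let $C$ be the cobordism from $\Sigma$ to a sphere $\Sigma'$ obtained by attaching 2-handles along $\gamma$ and $\iota\gamma$. Thus $\Sigma'$ is $\Sigma$ with $T_1,T_2$ replaced by discs, and $\iota$ induces a rotation of $\Sigma'$. Let $R$ be the resolution of $(\Sigma'\times\pp^1)/(\iota\times r)$.

The complement in $\pp^1$ of small discs around $\pm1$ is an annulus $I\times S^1$. So the part of $M_g\setminus\nu\Sigma$ coming from $T_1\cup T_2$ is $T_2\times I\times S^1$, and replacing it by $D^2\times I\times S^1$ gives $R\setminus\nu\Sigma'$. We push the torus into this part. The surgery of slope $\ell$ turns $T_2\times I$ into the union of $D^2\times I$ and two copies of the trace of the compression of $T_2$ along $\gamma$, one attached at each end. Therefore
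$$G_\infty=(M_p\setminus\nu\Sigma)\cup(C\times S^1)\cup(R\setminus\nu\Sigma').$$

The surface $R$ is rational with $b_2=6$, and $\Sigma'$ is a fibre of its ruling over $\pp^1/r$. So $R\setminus\nu\Sigma'\cong(\Sigma'\times D^2)\#4\CPb$, compatibly with the product structure of the boundary. Hence $G_\infty=M\#4\CPb$, where
$$M=(M_p\setminus\nu\Sigma)\cup(C\times S^1)\cup(\Sigma'\times D^2).$$
Now $M$ is the upper boundary of $(M_p\times I)\cup(C\times D^2)$, glued along $\nu\Sigma$. This cobordism consists of two five-dimensional 2-handles attached along $\iota\gamma$ and $\gamma$. The classes of these curves in $\pi_1(M_p)=\Lambda$ are $e_1$ and $\alpha e_1=e_2$.

Homotopic links in a four-manifold are isotopic. So, by \eqref{eq: ruled}, $M=\partial H\#3\CPb$, where $H$ is obtained from $T^2\times D^3$ by attaching two 2-handles that cancel its 1-handles. Then $H$ is a $D^3$-bundle over $S^2$. Thus $G_\infty$ is an $S^2$-bundle over $S^2$ blown up seven times.
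\end{proof}

\subsection{Four vanishing paths}

To cancel handles we need explicit vanishing paths for the four irreducible singular fibres of $M_p$. We obtain them from the slit construction of flat surfaces.

Let $E=\C/\Lambda$ and $E'=\C/\alpha\Lambda$, as in Notation \ref{nota: gauss}. Let $s\in\C^*$ be such that the segment $[-s/2,s/2]$ embeds in $E$. Slit $E$ and $E'$ along this segment and glue them crosswise. The result $\Sigma(s)$ is a triple cover of $E$ of type $\alpha$, branched at $\pm s/2$. The square of $\det\cE$ is the class of the branch divisor, which does not depend on $s$. By continuity $\det\cE$ is constant. So the covers $\Sigma(s)$ are fibres of one fibration $M_p\to\pp^1$, over points $\Phi(s)$ that depend holomorphically on $s$. Comparing branch points, we get
\begin{equation}\label{eq: branch}
\Phi(s)=\Phi(s')\quad\Longrightarrow\quad s\equiv\pm s'\bmod 2\Lambda .
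\end{equation}

Consider the four vectors
$$v=1+i,\quad 1+3i,\quad i(1+i),\quad i(1+3i).$$
Each is primitive both in $\Lambda$ and in $\alpha\Lambda$. For $s=\theta v$ with $0<\theta<1$, the images of $[s/2,v-s/2]$ in $E$ and $E'$ form a non-separating simple closed curve $a_v\subset\Sigma(s)$. As $\theta\to1$ the two branch points collide and $a_v$ shrinks to a node. So the path $\theta\mapsto\Phi(\theta v)$ ends at an irreducible singular fibre, with vanishing cycle $a_v$.

\begin{lem}\label{lem: paths}
The four paths $\Phi(\theta v)$, $0<\theta\le1$, are embedded and pairwise disjoint.
\end{lem}
\begin{proof}
A general closed geodesic of $E$ parallel to $v$ has trivial monodromy in $\Sigma(\theta v)$. So the normalization of the limit fibre is $\C/(\Z v+3\Lambda)$. These four lattices are distinct, hence so are the end points.

Suppose $\Phi(\theta v)=\Phi(\theta'v')$ with $0<\theta,\theta'<1$. If $v=v'$, then $\theta=\theta'$ by \eqref{eq: branch}. Otherwise $d:=|\det(v,v')|$ is 2, 4 or 10. By \eqref{eq: branch}, $n:=\theta d$ and $n':=\theta'd$ are even integers strictly between $0$ and $d$. So $d\ne2$, and $n=2$ if $d=4$. If $d=10$, then $\{v,v'\}=\{1+3i,-3+i\}$ and \eqref{eq: branch} gives $n'\equiv\pm3n\bmod20$, so $\{n,n'\}$ is $\{2,6\}$ or $\{4,8\}$. Exchanging $v$ and $v'$ if necessary, we may assume that $n\in\{2,4\}$.

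Let $\ell'$ be a general closed geodesic of $E$ parallel to $v'$. It has three closed lifts to $E\sqcup E'$; label the one in $E$ by 0 and those in $E'$ by 1 and 2. It meets the slit of $\Sigma(\theta v)$ in $n$ points. In $E'$, consecutive points of the slit lie on different lifts, because $\alpha\Lambda/\Z v'$ has index 2 in $\Lambda/\Z v'$. If $n=4$, then $v/10\equiv\pm3v'/10\bmod\Lambda$, so the four points occur along $\ell'$ in the same cyclic order as along the slit, up to reversal. In both cases the monodromy of $\ell'$ in $\Sigma(\theta v)$ is conjugate to $((01)(02))^{n/2}\ne1$. Its monodromy in $\Sigma(\theta'v')$ is trivial, a contradiction.
\end{proof}

Next we locate the curves $a_v$ with respect to the double cover. Let $\varphi\ge0$ be a smooth function of $|z_1|^2+|z_2|^2$ on $\C^2$, equal to 1 near the origin and supported in a small ball. For small $s$, let $\Sigma_s\subset E\times E$ be the surface that agrees with $(E\times0)\cup(0\times E)$ outside this ball, and inside it has equation
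$$z_1z_2=\frac{s^2}{16\alpha}\,\varphi .$$
On $\Sigma_s$ consider the maps to $E$ given by
$$p=z_1+\alpha z_2,\qquad g=z_1+z_2 .$$
The map $p$ is a cover of type $\alpha$ branched at $\pm s/2$, so it identifies $\Sigma_s$ with $\Sigma(s)$, smoothly in $s$. The map $g$ is a cover of type 1 branched at $\pm s/(2\sqrt\alpha)$, and its involution $\iota$ exchanges $z_1$ and $z_2$. By Lemma \ref{lem: type} we may use these two covers to construct $G_1$.

Consider the simple closed curves
$$c=\{\re z\in\Z\},\qquad c'=\{\re z+\im z\in\Z\}$$
of $E$. They meet transversally in the single point $0$.

\begin{lem}\label{lem: count}
The curve $g(a_{1+i})$ misses $c$ and crosses $c'$ exactly once. The curve $g(a_{1+3i})$ crosses $c$ exactly once. These crossings are transverse, and neither curve passes through $0$.
\end{lem}
\begin{proof}
For $s=\theta v$, the points of $\Sigma_s$ of the form $(x_1v,x_2v/\alpha)$ with $x_1,x_2\in\R/\Z$ form a circle. It is the union of the two coordinate circles of $(\R/\Z)^2$, with the crossing replaced by $x_1x_2=\theta^2\varphi/16$, that is, resolved into the quadrants $x_1x_2>0$. On this circle $p=(x_1+x_2)v$ runs twice through the segment $[s/2,v-s/2]$, so the circle is $a_v$.

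For $v=1+i$ we have $v/\alpha=1$, so $\re g=x_1+x_2$ and $\re g+\im g=2x_1+x_2$. The first function is never an integer on $a_v$, and the second is an integer only at $(\frac12,0)$. For $v=1+3i$ we have $v/\alpha=2+i$, so $\re g=x_1+2x_2$. This is an integer only at $(0,\frac12)$, where $g=i/2\neq0$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm: main}]
By Lemma \ref{lem: zero} we may identify $P$ with the result of the surgery of slope $\ell$. Let $\TT$ be the core of the $T^2\times D^2$ glued in by this surgery. Its meridian is $\mu=\ell$. Put $\lambda:=\mu_0-\ell$. Then $\lambda+m\mu=\mu_0+(m-1)\ell$, so $P(m)=G_m$. Claims (i) and (ii) follow from Theorem \ref{thm: sum}.

Since $H_1(G_0)=\Z$, the group $H_1(P\setminus\TT)$ is infinite. This group is the cokernel of the map $H_2(P)\to\Z$ given by intersection with $\TT$. So $\TT$ is nullhomologous.
\end{proof}

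\begin{proof}[Proof of Theorem \ref{thm: handles}]
By Theorem \ref{thm: sum} we may work with $G_1$.
\smallskip

(i) For small $\epsilon$ let
$$\DD=\{\epsilon\le|s|\le2\epsilon,\ \tfrac\pi6\le\arg s\le\pi\},\quad \DD_1=\DD\cap\{\arg s\le\tfrac\pi2\},\quad \DD_2=i\DD_1 .$$
By \eqref{eq: branch}, $\Phi$ embeds the disc $\DD$ in $\pp^1$. We truncate the four paths of Lemma \ref{lem: paths} to $|s|\ge2\epsilon$; by \eqref{eq: branch} again, they meet $\DD$ only at their initial points. The first two start on $\partial\DD_1$ and the last two on $\partial\DD_2$.

Over $\DD$ the fibration $M_p$ is the family $\Sigma_s$, which we trivialize $\iota$-equivariantly. We form $G_1$ by replacing this family with $M_g\setminus\nu\Sigma$, placing one of the two singular fibres of $M_g$ over each $\DD_j$. The part $U_j$ of $G_1$ over $\DD_j$ is then the resolution of $(\Sigma\times D^2)/(\iota\times r)$. Let $B_j$ be the preimage in $G_1$ of a thin neighbourhood of $\DD_j$ and its two paths. By Lemma \ref{lem: paths}, $B_1$ and $B_2$ are disjoint, and $B_j$ is obtained from $U_j$ by attaching 2-handles along two of the curves $a_v$.

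We claim that $B_1$ is built from a 0-handle and three 2-handles. For $s\in\DD_1$, the arguments of the branch points of $g$ lie between $\pi/24$ and $3\pi/8$ modulo $\pi$. So the branch points avoid $c\cup c'$, and we may take the trivialization to preserve $g^{-1}(c)$ and $g^{-1}(c')$ over $\DD_1$.

The projection $U_1\to\Sigma/\iota=E$ is a disc bundle away from the branch points. Over a small disc around a branch point, $U_1$ is the disc bundle of Euler number $-2$ over $S^2$. Decompose $E$ into a small disc around $0$, two thin bands along the rest of $c$ and $c'$, and the remaining disc, which contains both branch points. Over the last disc, $U_1$ consists of a 0-handle and two 2-handles. The two bands give two 1-handles, whose cocores lie over $c$ and $c'$. The small disc gives a third 2-handle.

By Lemma \ref{lem: count}, the curves $a_{1+i}$ and $a_{1+3i}$ miss this last handle. The curve $a_{1+i}$ meets the belt sphere over $c'$ once and misses the belt sphere over $c$. So it cancels the 1-handle over $c'$, and the slides involved create no intersections with the other belt sphere. Then $a_{1+3i}$ cancels the 1-handle over $c$. This proves the claim.

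Multiplication by $i$ on $E\times E$ maps $\Sigma_s$ to $\Sigma_{is}$ and $a_v$ to $a_{iv}$, and it commutes with $\iota$. So the same argument, with the curves $ic$ and $ic'$, applies to $B_2$.

The rest of $G_1$ lies over an annulus and contains only the three reducible singular fibres of Lemma \ref{lem: xiao}. So it is a cobordism made of three 2-handles. Turning $B_2$ upside down, we obtain a decomposition of $G_1$ with one 0-handle, nine 2-handles and one 4-handle.
\smallskip

(ii) Attaching $\Sigma\times D^2\times I$ to $(M_p\sqcup M_g)\times I$ gives a cobordism from $M_p\sqcup M_g$ to $G_1$, with one 1-handle, four 2-handles and one 3-handle. Let $M$ be the level just before the 3-handle. Choose an exceptional sphere $e\subset M_p$ that meets $\Sigma$ once, in its 2-cell. It survives in $M$ and meets the attaching sphere of the 3-handle once. A neighbourhood of these two spheres is a punctured $\CP\#\CPb$. Hence blowing down $e$ in $M$ gives $G_1\#\CP$.

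On the other hand, by \eqref{eq: ruled} this blow-down is $\partial H\#6\CPb$, where $H$ is obtained from $(T^2\times D^3)\natural(T^2\times D^3)$ by attaching four 2-handles. These handles identify the images under $p_*$ and $g_*$ of the four standard generators of $\pi_1(\Sigma)$. The two that come from the first summand of $\Sigma$ cancel two 1-handles. Two generators $x,y$ remain. The remaining relators are two commutators $[x,y]$ and two words whose classes $(\alpha-1)e_1$, $(\alpha-1)e_2$ form a basis of $\Lambda$.

Sliding these last two handles over each other and over a commutator, we turn the two words into $x$ and $y$. Homotopic attaching circles are isotopic in this dimension, so the two handles cancel the remaining 1-handles. Thus $\partial H$ is a connected sum of two $S^2$-bundles over $S^2$, and $G_1\#\CP\cong2\CP\#8\CPb$.
\end{proof}

\end{document}
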